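\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\title{A Spanning Ramsey Theorem for Bounded-Degree Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05D10, 05C55, 05C65, 05C70}
\keywords{Ramsey theory, monochromatic partition, bounded-degree hypergraph, absorption.}
\newtheorem{tha}{Theorem}
\renewcommand{\thetha}{\Alph{tha}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{sett}[thm]{Setup}
\newtheorem{df}[thm]{Definition}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\tw}{{\rm tw}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cX}{{\mathcal X}}
\begin{document}

\begin{abstract}
Let $F_1,F_2,\dots$ be $k$-uniform hypergraphs of maximum degree at most $\Delta$, where $F_n$ has $n$ vertices. We prove that the vertex set of any $b$-colored complete $k$-uniform hypergraph can be partitioned into a bounded number of monochromatic copies of them. For graphs our bound is $2^{O_b(\Delta)}$, which is optimal and proves a conjecture of Grinshpun and S\'ark\"ozy. For $k\ge3$ it is a tower of height $k$, which is optimal for $b\ge4$. The linearity of the Ramsey numbers of bounded-degree hypergraphs is a special case.
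\end{abstract}
\maketitle

\section{Introduction}

A {\bf $k$-graph} consists of a finite set of vertices and a family of its $k$-subsets, the edges. We write $K_t^{(k)}$ for the complete $k$-graph on $t$ vertices. As in \cite{I}, the {\bf degree} of a vertex counts its {\bf neighbors}, that is, the other vertices sharing an edge with it. (A vertex lying in $\Delta$ edges has degree at most $(k-1)\Delta$, so our upper bounds also apply to the other usual notion of degree.) The {\bf Ramsey number} $R_b(H)$ is the least $N$ such that a monochromatic copy of $H$ appears whenever the edges of $K_N^{(k)}$ receive $b$ colors. Put $\tw_1(x)=x$ and $\tw_{k+1}(x)=2^{\tw_k(x)}$.

The following theorem is due to Chv\'atal, R\"odl, Szemer\'edi and Trotter \cite{CRST} for graphs. It was extended to hypergraphs by Cooley et al.\ \cite{CFKO}, Nagle et al.\ \cite{NORS} and Ishigami \cite{I}.

\begin{tha}[Linear Ramsey numbers]\label{A}
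For all $k,b,\Delta$ there is a constant $c$ such that $R_b(H)\le cn$ for every $k$-graph $H$ with $n$ vertices and maximum degree at most $\Delta$.
\end{tha}

The size of $c$ is now well understood. For graphs, Dragani\'c and Sudakov \cite{DS} recently obtained $c=2^{O_b(\Delta)}$. If $k\ge3$ and each vertex lies in at most $\Delta$ edges, one can take $c=\tw_k(O_{k,b}(\Delta))$, by \cite{DS} for $k=3$ and by Conlon, Fox and Sudakov \cite{CFS} for $k\ge4$. Brada\v{c}, Hunter and Sudakov \cite{BHS} gave a matching lower bound for $b\ge4$.

Theorem \ref{A} provides one monochromatic copy on a constant proportion of the vertices. Repeated use of it covers all $N$ vertices with $O(\log N)$ copies. The spanning form of the problem asks whether a constant number is enough. It goes back to Erd\H{o}s, Gy\'arf\'as and Pyber \cite{EGP}, who proved this for cycles.

A {\bf $\Delta$-sequence} is a sequence $F_1,F_2,\dots$ of $k$-graphs of maximum degree at most $\Delta$ in which $F_n$ has $n$ vertices. Given a $\Delta$-sequence and a coloring, a set of $n$ vertices is a {\bf tile} if it is the vertex set of a monochromatic copy of $F_n$. In particular, single vertices are tiles. Let $\tau_{k,b}(\Delta)$ be the least $\tau$ such that, for every $\Delta$-sequence, every $N$ and every $b$-coloring of $K_N^{(k)}$, the vertex set can be partitioned into at most $\tau$ tiles.

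Any bound on $\tau_{k,b}(\Delta)$ implies Theorem \ref{A}. Indeed, let $H$ have $n\ge2$ vertices and maximum degree at most $\Delta$. Let $F_j$ be edgeless for $j<n$, and let it be $H$ together with isolated vertices for $j\ge n$. In a coloring with no monochromatic $H$ all tiles have fewer than $n$ vertices, whence
\begin{equation}\label{lower}
\tau_{k,b}(\Delta)\ge \frac{R_b(H)-1}{n-1}\ge\frac{R_b(H)}{n}.
\end{equation}
For graphs, the following was known.

\begin{tha}[Grinshpun--S\'ark\"ozy (2016) \cite{GS}]
$2^{\Omega(\Delta)}\le\tau_{2,2}(\Delta)\le 2^{O(\Delta\log\Delta)}$.
\end{tha}

Grinshpun and S\'ark\"ozy conjectured that for every $b$ there is a constant $C_b$ such that $\tau_{2,b}(\Delta)\le2^{\Delta^{C_b}}$ for all $\Delta\ge2$.

\begin{tha}[Corsten--Mendon\c{c}a (2024) \cite{CM}]
For every $b$, the number $\tau_{2,b}(\Delta)$ is at most triply exponential in a power of $\Delta$.
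\end{tha}

Gir\~ao and Janzer \cite{GJ} obtained the bound $2^{O_b(\Delta)}$ for sequences of bipartite graphs. For $k\ge3$, bounded partitions were found for particular sequences, such as loose cycles \cite{GyS} and tight cycles \cite{BCFPS}. We know of no earlier proof that $\tau_{k,b}(\Delta)$ is finite for $k\ge3$. Our result is as follows.

\begin{thm}[Main Theorem]\label{main}
There are constants $C$ and $C_k$ such that the following hold for all $b\ge2$ and $\Delta\ge k-1$.
\begin{itemize}
\item[(i)] $\tau_{2,b}(\Delta)\le b^{Cb\Delta}$.
\item[(ii)] For $k\ge3$ we have $\tau_{k,b}(\Delta)\le R_b\big(K^{(k)}_{400\Delta+1}\big)^{C_k\Delta}$. In particular, $\tau_{k,b}(\Delta)\le\tw_k(O_{k,b}(\Delta))$.
\end{itemize}
\end{thm}

Part (i) proves the conjecture with a linear exponent, and it is new already for two colors. Taking $H=K_{\Delta+1}^{(k)}$ in (\ref{lower}) and using the classical lower bounds for cliques (see \cite{GRS}), we get
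\[
\tau_{2,b}(\Delta)=2^{\Theta_b(\Delta)}\quad(b\ge2),\qquad
\tau_{k,b}(\Delta)=\tw_k(\Theta_{k,b}(\Delta))\quad(k\ge3,\ b\ge4)
\]
as $\Delta\to\infty$. We do not determine the tower height when $k\ge3$ and $b\in\{2,3\}$. By (\ref{lower}) and (ii), it is the same as for the Ramsey numbers of cliques, where it is a well-known open problem.

The host need not be complete. P\'osa \cite{P} showed that a graph of independence number $\alpha$ can be partitioned into at most $\alpha$ cycles, edges and vertices. We obtain an analogue for all $\Delta$-sequences.

\begin{thm}\label{alpha}
There is a constant $C$ such that, for all $b,\Delta,\alpha\ge1$ and every $\Delta$-sequence of graphs, every $b$-edge-colored graph of independence number at most $\alpha$ can be partitioned into at most $(2b\alpha)^{Cb\Delta}$ tiles.
\end{thm}

For $b=1$ and large $\alpha$ the exponent has the right order, because there are $K_{\Delta+1}$-free graphs with independence number $\alpha$ and $\alpha^{\Omega(\Delta)}$ vertices \cite{Sp}.

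\medskip
The proof uses no regularity lemma and no blow-up lemma, and it borrows three ideas. The first is absorption \cite{EGP}, with a chain of absorbers whose length is limited by a Ramsey argument, as in \cite{BCFPS,CM}. The second is Montgomery's template \cite{M}. The third is the method of Dragani\'c and Sudakov \cite{DS}, who embed a graph in rounds along one fixed clique. We need a weighted version of their argument in which some images are prescribed (Lemma \ref{embed}), and we prove it in full.

The new step is the Main Lemma, which covers \emph{every} vertex of a small leftover set. A random clique can be used to cover any given leftover vertex with reasonable probability, but a direct union bound calls for $\log N$ cliques. We replace each vertex by the colors it sees on a second, independent sample. The number of possibilities is then independent of $N$, and only its logarithm enters the bound. This is reminiscent of the double sampling in the $\varepsilon$-net theorem \cite{HW}.

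\section{Statements of Embedding Lemma and Main Lemma}

We write $[a]=\{1,\dots,a\}$. Distances in a $k$-graph are measured in the graph that joins neighbors. Subsequences keep their order but need not be consecutive, and $(W,X)$ denotes the concatenation of $W$ and $X$.

\begin{sett}\label{setup}
Fix integers $k\ge2$ and $b,\Delta\ge1$, and a $\Delta$-sequence $F_1,F_2,\dots$ of $k$-graphs. Fix a $k$-graph $G$ on a vertex set $V$, not necessarily complete, whose edges have colors in $[b]$. Put
\[
D=100\Delta,\qquad L=2^{(D+1)^{k-1}}.
\]
\end{sett}

\begin{df}[Cliques]
For $c\in[b]$, a sequence of vertices is a {\bf $c$-clique} if its terms are distinct and any $k$ of them form an edge of color $c$.
\end{df}

We use Ramsey's theorem in a form in which the beginning of a monochromatic clique is announced, within a short list, before the rest of it is seen.

\begin{df}[Guides]
Let $m>4D$ and $q\ge1$ be integers. Suppose that each sequence $z$ of fewer than $m$ distinct vertices is assigned a set $P(z)$ of at most $q$ pairs $(c,W)$, where $c\in[b]$ and $W$ is a subsequence of $z$ of length $3D$.

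A vertex $u$ {\bf closes} $(z_1,\dots,z_j)$ if, for some $i\le j$, there are a pair $(c,W)\in P(z_1,\dots,z_i)$ and a subsequence $X$ of $(z_{i+1},\dots,z_j)$ of length $D$ such that $(W,X,u)$ is a $c$-clique. We call $P$ an {\bf $(m,q)$-guide} if, in every sequence of $m$ distinct vertices, some term closes the sequence of its predecessors.
\end{df}

Theorems \ref{main} and \ref{alpha} will both be deduced from the next statement.

\begin{thm}\label{general}
There is an absolute constant $C$ such that, if $G$ has an $(m,q)$-guide, then $V$ can be partitioned into at most $(bmqL)^{Ck}$ tiles.
\end{thm}

Until Theorem \ref{general} is proved, we fix an $(m,q)$-guide $P$ and set
\[
K=128\,bDL^2m^9,\qquad Q=8bq\,m^{k+2},\qquad
\delta=\frac1{8Qm^{2D+1}},\qquad \varepsilon=\frac{\delta}{4D^5K}.
\]

\begin{lemma}[Embedding Lemma]\label{embed}
Let $\mu$ be a probability measure on $V$ and let $c\in[b]$. There is a set $\cB_c\subset V^{3D}\times V^D$ with
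\begin{equation}\label{Bsmall}
\mu^{4D}(\cB_c)\le(2bm^9)^{-D}
\end{equation}
and with the following property. Let $H$ be a $k$-graph with $n$ vertices and maximum degree at most $D$, and let $s_1,\dots,s_\ell$, where $\ell\ge1$, be vertices of $H$ at pairwise distance at least $5$. Suppose that $B\subset V$, $W\in V^{3D}$, $u_1,\dots,u_\ell\in V$ and $X_1,\dots,X_\ell\in V^D$ satisfy:
\begin{itemize}
\item[(a)] $\mu(x)\le 1/\big(K(n+|B|)\big)$ for every $x\in V$;
\item[(b)] the vertices $u_a$ and the terms of the sequences $X_a$ are all distinct and lie outside $B$;
\item[(c)] for each $a$, both $(W,X_a)$ and $(X_a,u_a)$ are $c$-cliques, and $(W,X_a)\notin\cB_c$.
\end{itemize}
Then $H$ has a copy of color $c$, disjoint from $B$, in which each $s_a$ is mapped to $u_a$. Every other vertex of this copy is a term of some $X_a$ or has positive measure.
\end{lemma}

\begin{df}[Absorbable vertices]
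Let $Z_1,\dots,Z_j$ be disjoint nonempty subsets of $V$, where $1\le j<m$, and choose $z_i\in Z_i$ uniformly and independently. A vertex $u$ outside these sets is {\bf absorbable} by $(Z_1,\dots,Z_j)$ if
\[
\Prob[u\mbox{ closes }(z_1,\dots,z_j)]\ge1/m.
\]
\end{df}

\begin{lemma}[Main Lemma -- Covering All Absorbable Vertices]\label{cover}
Let $Z_1,\dots,Z_j$, where $1\le j<m$, be disjoint subsets of $V$, each of size at least $M\ge1$. Let $U$ be a set of vertices absorbable by $(Z_1,\dots,Z_j)$, and let $B\subset V\setminus U$. If $|U|\le\varepsilon M$ and $|B|\le\varepsilon M$, then $U$ can be covered by at most $Q$ disjoint tiles which lie in $(U\cup Z_1\cup\dots\cup Z_j)\setminus B$ and have at most $D^4|U|$ vertices in total.
\end{lemma}

We also quote the following result.

\begin{tha}[Montgomery \cite{M}]\label{template}
There is a constant $h_0\ge1$ such that for each integer $h\ge h_0$ there is a bipartite graph of maximum degree at most $100$, with classes $S$ and $Y\,\dot\cup\, Z$, where $|S|=3h$ and $|Y|=|Z|=2h$, that has the following property. For every $Z^*\subset Z$ with $|Z^*|=h$ there is a perfect matching between $S$ and $Y\cup Z^*$.
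\end{tha}

\section{Proof of Main Lemma}

We begin with the Embedding Lemma. The rounds and the safe lists below follow \cite{DS}.

\begin{proof}[Proof of Lemma \ref{embed}]
Put $\theta=2/K$ and $\eta=\theta/(2D)$. A {\bf pattern} is a family of subsets of $[D]$, each of size at most $k-1$. There are at most $L$ patterns.

Consider any $W=(w_1,\dots,w_{3D})\in V^{3D}$. For $i\in[3D]$, a sequence $y\in V^s$ with $s\le D$, and a pattern $\cJ$ whose members lie in $[s]$, define
\[
C_i(y,\cJ)=\big\{x\in V:\ \big((y_r)_{r\in J},x,w_{i+1},\dots,w_{3D}\big)\mbox{ is a $c$-clique for all }J\in\cJ\big\}.
\]
This set is unchanged if further terms are appended to $y$. For $y\in V^D$, let $S_i(y)$ be the union of those sets $C_i(y,\cJ)$ that have measure less than $\theta$. Thus $\mu(S_i(y))\le L\theta$, and $S_i(y)$ depends on $W$ only through $w_{i+1},\dots,w_{3D}$.

Call $y\in V^D$ {\bf bad} for $W$ if $w_i\in S_i(y)$ for at least $2D$ values of $i$. Call $y\in V^s$, where $0\le s\le D$, {\bf safe} for $W$ if
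\[
\mu^{D-s}\{y'\in V^{D-s}:\ (y,y')\mbox{ is bad for }W\}<\eta^{D-s}.
\]
For $s=D$ this says that $y$ is not bad. Markov's inequality shows that
\begin{equation}\label{safe}
\mu\{x:\ (y,x)\mbox{ is not safe}\}<\eta\qquad\mbox{if $y$ is safe and $s<D$.}
\end{equation}
Let $\cB_c$ be the set of pairs $(W,X)$ such that some subsequence of $X$, possibly the empty one, is not safe for $W$.

To verify (\ref{Bsmall}), fix $y\in V^D$ and a set of $2D$ indices, and sample $w_{3D},\dots,w_1$ from $\mu$ in this order. The probability that $w_i\in S_i(y)$ at all the chosen indices is at most $(L\theta)^{2D}$. Hence, if $\beta(W)$ denotes the $\mu^D$-measure of the sequences that are bad for $W$, the expectation of $\beta(W)$ is at most $2^{3D}(L\theta)^{2D}$. For each $W$ and $s$, the sequences of length $s$ that are not safe have measure at most $\beta(W)/\eta^D$. Since $X$ has $2^D$ subsequences,
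\[
\mu^{4D}(\cB_c)\le 2^D\eta^{-D}\,2^{3D}(L\theta)^{2D}=(32DL^2\theta)^D=(2bm^9)^{-D}.
\]

Now suppose that (a)--(c) hold. We build an injective partial map $\varphi$ from $V(H)$ to $V\setminus B$ in rounds $0,1,\dots,3D$. Each unembedded vertex carries a {\bf list} of the images of its embedded neighbors, and new images are appended at the end. After round $i$ the following will hold.
\begin{itemize}
\item[(I)] Every fully embedded edge is mapped to an edge of color $c$.
\item[(II)] For every other edge, the images of its embedded vertices, followed by $w_{i+1},\dots,w_{3D}$, form a $c$-clique.
\item[(III)] The list of every unembedded vertex is safe for $W$.
\end{itemize}

In round $0$, map $s_a$ to $u_a$ and the neighbors of $s_a$ to distinct terms of $X_a$, for every $a$. The edges through $s_a$ are mapped into the $c$-clique $(X_a,u_a)$. Because the $s_a$ are at distance at least $5$, the embedded vertices of any other edge are mapped into a single $X_a$. The same is true of the embedded neighbors of an unembedded vertex, so its list can be ordered as a subsequence of some $X_a$. Therefore (c) gives (I)--(III).

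Consider round $i\ge1$. Let $v$ be unembedded at the start of this round, with list $y$. For each edge through $v$, take the set of positions in $y$ of the images of its embedded vertices. These sets form a pattern $\cJ$, and we call $C_i(y,\cJ)$ the {\bf candidate set} of $v$. It contains $w_i$, by (II) for round $i-1$. Call $v$ {\bf active} if its candidate set has measure at least $\theta$.

Choose a maximal set of active vertices no two of which are neighbors, and embed them one at a time. When $v$ is treated, $B$ and the current image of $\varphi$ together have measure less than $1/K=\theta/2$, by (a). Each unembedded neighbor of $v$ has a list of length less than $D$. So, by (\ref{safe}), the choices of $\varphi(v)$ that would violate (III) have measure at most $D\eta=\theta/2$. Thus some candidate of positive measure avoids all these sets, and we take it as $\varphi(v)$. Every edge gains at most one embedded vertex in this round, so the definition of the candidate set preserves (I) and (II).

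Suppose that some vertex $v$ is never embedded. Whenever $v$ is active, one of its neighbors is embedded in that round, by maximality. So $v$ is inactive in at least $2D$ of the rounds $1,\dots,3D$. Let $y^*\in V^D$ be any extension of the final list of $v$. If $v$ is inactive in round $i$, then its candidate set has the form $C_i(y^*,\cJ)$, has measure less than $\theta$ and contains $w_i$. Hence $w_i\in S_i(y^*)$. It follows that every such $y^*$ is bad, contrary to (III). So $\varphi$ is defined on all of $V(H)$, and (I) completes the proof.
\end{proof}

We turn to Lemma \ref{cover}. Let $\mu$ be the average of the uniform measures on $Z_1,\dots,Z_j$. Each vertex has measure at most $1/M$. Apply Lemma \ref{embed} to $\mu$ and each color, and put $\cB=\bigcup_{c}\cB_c$.

Let $z=(z_1,\dots,z_j)$, where the $z_i\in Z_i$ are uniform and independent. There are at most $m^s$ ways to select $s$ positions of $z$, and the law of each resulting subsequence is pointwise at most $m^s\mu^s$. Therefore
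\begin{equation}\label{sub}
\Prob[z\mbox{ has a subsequence in }\cX]\le m^{2s}\mu^s(\cX)\qquad\mbox{for all }\cX\subset V^s.
\end{equation}

For $u\in U$, $c\in[b]$ and $W\in V^{3D}$, define
\[
\cX(u,c,W)=\{X\in V^D:\ (W,X)\mbox{ and }(X,u)\mbox{ are $c$-cliques, and }(W,X)\notin\cB\}.
\]

\begin{claim}[Few cliques serve all vertices]\label{few}
There is a set of at most $Q$ pairs $(c,W)$ such that every $u\in U$ satisfies $\mu^D(\cX(u,c,W))\ge\delta$ for at least one of these pairs.
\end{claim}

\begin{proof}
By (\ref{Bsmall}) and (\ref{sub}), the probability that $z$ has a subsequence in $\cB$ is at most
\[
m^{8D}\,b\,(2bm^9)^{-D}\le \frac1{2m}.
\]
So each $u\in U$ closes $z$ by means of some $(W,X)\notin\cB$ with probability at least $1/(2m)$. Put $\rho=1/(4m^2)$. For $i\in[j]$, let $U_i$ be the set of $u\in U$ for which this happens with probability at least $2\rho$ using the index $i$ in the definition of closing. Then $U=\bigcup_iU_i$. Put $T=8bm^{k+1}$. Since $Q=mTq$, it suffices to find $Tq$ pairs for each $U_i$.

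Fix $i$, and write $z'=(z_1,\dots,z_i)$ and $z''=(z_{i+1},\dots,z_j)$. A {\bf profile} is a map $\pi$ from the $(k-1)$-subsets of $\{i+1,\dots,j\}$ to $\{0,1,\dots,b\}$. There are at most $(b+1)^{m^{k-1}}$ profiles. A vertex $u\in U$ and a value of $z''$ determine the profile $\pi_{u,z''}$ that sends $J$ to the color of $\{u\}\cup\{z_r:r\in J\}$, or to $0$ if this set is not an edge.

Say that $z'$ {\bf serves} $(z'',\pi)$ if there are a pair $(c,W)\in P(z')$ and a subsequence $X$ of $z''$ of length $D$ such that
\begin{itemize}
\item $(W,X)$ is a $c$-clique outside $\cB$, and
\item $\pi$ takes the value $c$ on every $(k-1)$-set of positions of terms of $X$.
\end{itemize}
This relation does not refer to any vertex of $U$. Call $(z'',\pi)$ {\bf popular} if a random $z'$ serves it with probability at least $\rho$.

For $u\in U_i$, the probability over $(z',z'')$ that $z'$ serves $(z'',\pi_{u,z''})$ is at least $2\rho$. As $z'$ and $z''$ are independent,
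\begin{equation}\label{popular}
\Prob_{z''}[(z'',\pi_{u,z''})\mbox{ is popular}]\ge\rho\qquad\mbox{for every }u\in U_i.
\end{equation}

Take $T$ independent copies of $z'$. Call $z''$ {\bf exceptional} if, for some profile $\pi$, the pair $(z'',\pi)$ is popular but is served by none of the copies. A fixed $z''$ is exceptional with probability at most
\[
(b+1)^{m^{k-1}}e^{-\rho T}\le e^{bm^{k-1}-2bm^{k-1}}\le e^{-m}\le\rho/2,
\]
where we used $m>400$. We may therefore fix the $T$ copies so that a random $z''$ is exceptional with probability at most $\rho/2$. The guide assigns to these copies at most $Tq$ pairs $(c,W)$ in total, and these are the pairs we choose.

Let $u\in U_i$ be arbitrary. By (\ref{popular}), with probability at least $\rho/2$ the sequence $z''$ is not exceptional and $(z'',\pi_{u,z''})$ is popular. In that event $(z'',\pi_{u,z''})$ is served by one of the copies, so $z''$ has a subsequence in $\cX(u,c,W)$ for one of the chosen pairs. Some single pair does this with probability at least $\rho/(2Tq)$. For that pair, (\ref{sub}) gives
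\[
\mu^D(\cX(u,c,W))\ge\frac{\rho}{2Tq\,m^{2D}}=\delta.\qedhere
\]
\end{proof}

By Claim \ref{few}, we can partition $U$ into at most $Q$ nonempty classes, each associated with a pair $(c,W)$ such that $\mu^D(\cX(u,c,W))\ge\delta$ for all its members $u$. We cover the classes one after another. A class of size $\ell$ will receive one tile, which has $D^4\ell$ vertices and lies in the union of the class and $Z_1\cup\dots\cup Z_j$.

Let $\{u_1,\dots,u_\ell\}$ be the next class, with pair $(c,W)$. Let $B'$ be the union of $B$ and the tiles made so far, and put $n=D^4\ell$. A ball of radius $4$ in $F_n$ has at most $5\Delta^4\le D^4$ vertices. So $F_n$ contains vertices $s_1,\dots,s_\ell$ at pairwise distance at least $5$.

For $a=1,\dots,\ell$ in turn, choose a sequence $X_a\in\cX(u_a,c,W)$ of positive measure that avoids $B'$ and the terms of $X_1,\dots,X_{a-1}$. This is possible because at most
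\[
|B|+D^4|U|+D|U|\le2D^4\varepsilon M
\]
vertices are to be avoided, and the sequences meeting them have measure at most $2D^5\varepsilon<\delta$.

Conditions (b) and (c) of Lemma \ref{embed} now hold with $H=F_n$ and with $B'$ in place of $B$. So does (a), since
\[
K(n+|B'|)\le K(|B|+D^4|U|)\le2KD^4\varepsilon M\le M.
\]
That lemma gives the required tile, and the proof of the Main Lemma is complete.\qed

\section{Proof of the Main Theorem}

We first prove Theorem \ref{general}, and then construct the guides. The first claim is Theorem \ref{A} in our setting, obtained as in \cite{DS}.

\begin{claim}[One copy]\label{one}
Let $H$ be a $k$-graph with $n\ge1$ vertices and maximum degree at most $D$. Every set $U\subset V$ with $|U|\ge Kn$ contains a monochromatic copy of $H$.
\end{claim}

\begin{proof}
Put $t=4D+1$ and $N=|U|$, so that $N\ge m\ge t$. Since $G$ has a guide, any $m$ vertices contain a monochromatic clique of order $t$. Hence $U$ contains at least $\binom Nt/\binom mt\ge(N/m)^t$ such cliques. Let $\mu$ be uniform on $U$. For some color $c$, the $c$-cliques of length $t$ have $\mu^t$-measure at least $1/(bm^t)$, which exceeds $(2bm^9)^{-D}$. So $U$ contains a $c$-clique $(W,X,u)$ with $(W,X)\notin\cB_c$. Apply Lemma \ref{embed} with $\ell=1$ and $B=\emptyset$.
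\end{proof}

\begin{claim}[Greedy covering]\label{greedy}
Let $U\subset V$ and $0<\lambda<1$, and let $g$ be an integer with $0\le g\le|U|-\lfloor\lambda|U|\rfloor$. Then some $g$-subset of $U$ can be partitioned into at most $\lceil2K\ln(1/\lambda)\rceil$ tiles.
\end{claim}

\begin{proof}
By Claim \ref{one}, a nonempty set $U'$ contains a tile of every size from $1$ to $\max\{1,\lfloor|U'|/K\rfloor\}$, and this maximum is at least $|U'|/(2K)$. Repeatedly remove a tile of this maximum size, making the last tile smaller if necessary so that exactly $g$ vertices are removed. After $r$ full steps at most $e^{-r/(2K)}|U|$ vertices remain, which gives the bound.
\end{proof}

Put $\kappa=7\Delta^2K$.

\begin{claim}[Absorbers]\label{absorber}
Every set $U\subset V$ with $|U|\ge\kappa h_0$ has subsets $Z\subset A\subset U$ with $|Z|\ge|U|/\kappa$ and the following property. For every $Z'\subset Z$ with $|Z'|\le|Z|/2$, the set $A\setminus Z'$ can be partitioned into at most $2K+1$ tiles.
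\end{claim}

\begin{proof}
We may assume that $h_0$ is an integer. Let $h=\lfloor|U|/\kappa\rfloor\ge h_0$ and $n=3h(\Delta^2+1)$. A ball of radius $2$ in $F_n$ has at most $\Delta^2+1$ vertices, so $F_n$ has a set $S$ of $3h$ vertices at pairwise distance at least $3$. Take the graph $\Gamma$ of Theorem \ref{template} on $S$ and two sets $Y,Z$ of new vertices.

Form a $k$-graph $F^+$ from $F_n$ by deleting $S$ and adding $Y\cup Z$. Each edge $e$ through a vertex $s\in S$ is replaced by the edges $(e\setminus\{s\})\cup\{y\}$, where $y$ runs over the neighbors of $s$ in $\Gamma$. A new vertex has degree at most $100\Delta$. An old vertex had at most one neighbor in $S$, so its degree is at most $\Delta+99\le D$. Also, $F^+$ has $n+h\le7\Delta^2h$ vertices.

By Claim \ref{one}, $U$ contains a monochromatic copy of $F^+$. We identify $F^+$ with this copy and let $A$ be its vertex set. Note that $|Z|=2h\ge|U|/\kappa$.

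Let $Z'\subset Z$ with $|Z'|\le h$. By Claim \ref{greedy} with $\lambda=1/2$, we can remove exactly $h-|Z'|$ further vertices from $Z\setminus Z'$ using at most $2K$ tiles. This leaves a set $Z^*\subset Z$ of size $h$. Send each $s\in S$ to its partner in a perfect matching between $S$ and $Y\cup Z^*$. This yields a monochromatic copy of $F_n$ on all the remaining vertices of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Put $U_0=V$. For $j=1,2,\dots$, as long as $|U_{j-1}|\ge\kappa h_0$, do the following.
\begin{itemize}
\item[(1)] Take $Z_j\subset A_j\subset U_{j-1}$ from Claim \ref{absorber}.
\item[(2)] Apply Claim \ref{greedy} to $U_{j-1}\setminus A_j$ with $\lambda=\varepsilon/(D^4\kappa)$. After the tiles are removed, the remaining set $Y_j$ satisfies
\begin{equation}\label{Ysmall}
D^4|Y_j|\le\varepsilon|U_{j-1}|/\kappa\le\varepsilon|Z_j|.
\end{equation}
\item[(3)] Let $E_j$ be the set of vertices of $Y_j$ that are absorbable by $(Z_1,\dots,Z_j)$, and put $U_j=Y_j\setminus E_j$.
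\end{itemize}

The set $Z_m$ is never constructed. Otherwise, choose $z_j\in Z_j$ uniformly and independently for $j\in[m]$. For $j\ge2$ we have $Z_j\subset U_{j-1}$, so $z_j$ closes $(z_1,\dots,z_{j-1})$ with probability less than $1/m$. For $j=1$ this probability is $0$. With positive probability no term closes the sequence of its predecessors, contrary to the definition of a guide. So the process stops after $J<m$ stages, with $|U_J|<\kappa h_0$.

The vertices not yet in tiles are those of $U_J$ and of the sets $A_j$ and $E_j$. We cover $E_J,E_{J-1},\dots,E_1$, in this order, by Lemma \ref{cover}. For $E_j$ we use the sets $Z_1,\dots,Z_j$, and we let $B$ be the union of the tiles made for $E_{j+1},\dots,E_J$. By (\ref{Ysmall}) we have $|Z_1|\ge\dots\ge|Z_j|$, so we may take $M=|Z_j|$. The sets $E_j,\dots,E_J$ are disjoint subsets of $Y_j$. Thus (\ref{Ysmall}) gives $|E_j|\le\varepsilon M$ and $|B|\le D^4|Y_j|\le\varepsilon M$, and the lemma applies.

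These tiles meet $A_i$ only inside $Z_i$, and only those made for $E_i,\dots,E_J$ meet it at all. Hence they use at most $D^4|Y_i|\le|Z_i|/2$ vertices of $Z_i$. By Claim \ref{absorber}, what is left of $A_i$ can be partitioned into at most $2K+1$ tiles. Finally, each vertex of $U_J$ is a tile by itself.

The total number of tiles is at most
\[
m\Big(Q+2K+1+\big\lceil2K\ln(D^4\kappa/\varepsilon)\big\rceil\Big)+\kappa h_0.
\]
Put $\Lambda=bmqL$. Then $D\le m\le\Lambda$, $K\le128\Lambda^{10}$, $\kappa\le7\Lambda^2K$ and $Q\le8\Lambda^{k+2}$. Moreover, $\ln(D^4\kappa/\varepsilon)=O((D+k)\ln\Lambda)$. The total is therefore at most $\Lambda^{Ck}$ for an absolute constant $C$.
\end{proof}

For graphs, the linear exponent comes from the fact that the Erd\H{o}s--Szekeres proof of Ramsey's theorem yields a guide with very short lists.

\begin{claim}[Guides for graphs]\label{tree}
If $k=2$ and $G$ has independence number at most $\alpha$, then $G$ has an $(m,b)$-guide with $m=(2b\alpha)^{4bD}$.
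\end{claim}

\begin{proof}
Give color $0$ to the non-edges. Given distinct vertices $z_1,z_2,\dots$, we place them one at a time on words over $\{0,1,\dots,b\}$. The vertex $z_j$ starts at the empty word. If its current word is occupied by a vertex $x$, then it appends the color of $\{x,z_j\}$. It settles on the first unoccupied word that it reaches.

Call $x$ a {\bf $c$-ancestor} of $z_j$ if $z_j$ meets $x$ and appends $c$ there. Every vertex that $z_j$ meets after $x$ was placed after $x$ and also has $x$ as a $c$-ancestor. So the $c$-ancestors of $z_j$, followed by $z_j$, form a subsequence in which all pairs have color $c$. Denote this subsequence by $W_c(z_j)$. It is determined by $z_1,\dots,z_j$. Define
\[
P(z_1,\dots,z_i)=\{(c,W_c(z_i)):\ c\in[b]\mbox{ and $W_c(z_i)$ has length }3D\}.
\]

Suppose that for some $c\in[b]$ the vertex $z_j$ has at least $4D$ $c$-ancestors, and let $x_1,\dots,x_{4D}$ be the first of them. If $x_{3D}=z_i$, then $W_c(z_i)=(x_1,\dots,x_{3D})$. Taking $X=(x_{3D+1},\dots,x_{4D})$, we see that $z_j$ closes $(z_1,\dots,z_{j-1})$.

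Consequently, if no term closes the sequence of its predecessors, each occupied word has fewer than $4bD$ nonzero letters. It also has at most $\alpha-1$ zeros, because $W_0(z_j)$ is an independent set. The number of such words is at most
\[
\sum_{l<4bD}b^l\alpha^{l+1}\le4bD\,(b\alpha)^{4bD}<(2b\alpha)^{4bD}.
\]
Distinct terms occupy distinct words, so the sequence has fewer than $m$ terms.
\end{proof}

For $k=2$ we have $L=2^{D+1}$, so Theorem \ref{general} and Claim \ref{tree} give Theorem \ref{alpha}. Its case $\alpha=1$ is Theorem \ref{main}(i).

Finally, let $k\ge3$, $b\ge2$ and $\Delta\ge k-1$, and let $G$ be complete. Put $m=R_b\big(K^{(k)}_{4D+1}\big)$. Let $P(z)$ consist of all pairs $(c,W)$ in which $c\in[b]$ and $W$ is a subsequence of $z$ of length $3D$. Every sequence of $m$ distinct vertices has a monochromatic subsequence $(W,X,u)$ of length $4D+1$. Hence $P$ is an $(m,q)$-guide with $q=bm^{3D}$.

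A random coloring shows that $m\ge2^{\Omega_k(D^{k-1})}$, so $L\le m^{O_k(1)}$. Also $b\le m^k$, since otherwise all edges of $K_m^{(k)}$ could be given different colors. Theorem \ref{general} now yields
\[
\tau_{k,b}(\Delta)\le(bmqL)^{Ck}\le m^{C_k\Delta}.
\]
By the theorem of Erd\H{o}s and Rado \cite{ER}, $m\le\tw_k(O_{k,b}(\Delta))$. Since $k\ge3$, a bound of the same form holds for $m^{C_k\Delta}$. This proves Theorem \ref{main}(ii).\qed

\begin{thebibliography}{99}
\bibitem{BHS} D.~Brada\v{c}, Z.~Hunter and B.~Sudakov, Lower bounds for Ramsey numbers of bounded degree hypergraphs, {\tt arXiv:2502.20863}.
\bibitem{BCFPS} S.~Bustamante, J.~Corsten, N.~Frankl, A.~Pokrovskiy and J.~Skokan, Partitioning edge-colored hypergraphs into few monochromatic tight cycles, {\em SIAM J. Discrete Math.} {\bf 34} (2020).
\bibitem{CRST} V.~Chv\'atal, V.~R\"odl, E.~Szemer\'edi and W.~T.~Trotter, Jr., The Ramsey number of a graph with bounded maximum degree, {\em J. Combin. Theory} {\bf B 34} (1983).
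\bibitem{CFS} D.~Conlon, J.~Fox and B.~Sudakov, Ramsey numbers of sparse hypergraphs, {\em Random Structures Algorithms} {\bf 35} (2009).
\bibitem{CFKO} O.~Cooley, N.~Fountoulakis, D.~K\"uhn and D.~Osthus, Embeddings and Ramsey numbers of sparse $k$-uniform hypergraphs, {\em Combinatorica} {\bf 29} (2009).
\bibitem{CM} J.~Corsten and W.~Mendon\c{c}a, Tiling edge-coloured graphs with few monochromatic bounded-degree graphs, {\em Combinatorica} {\bf 44} (2024).
\bibitem{DS} N.~Dragani\'c and B.~Sudakov, Ramsey numbers of sparse graphs: the power of many cliques, {\tt arXiv:2612.02430}.
\bibitem{EGP} P.~Erd\H{o}s, A.~Gy\'arf\'as and L.~Pyber, Vertex coverings by monochromatic cycles and trees, {\em J. Combin. Theory} {\bf B 51} (1991).
\bibitem{ER} P.~Erd\H{o}s and R.~Rado, Combinatorial theorems on classifications of subsets of a given set, {\em Proc. London Math. Soc.} (3) {\bf 2} (1952).
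\bibitem{GJ} A.~Gir\~ao and O.~Janzer, Tiling with monochromatic bipartite graphs of bounded maximum degree, {\em Mathematika} {\bf 70} (2024).
\bibitem{GRS} R.~L.~Graham, B.~L.~Rothschild and J.~H.~Spencer, {\em Ramsey Theory}, 2nd ed., Wiley, 1990.
\bibitem{GS} A.~Grinshpun and G.~N.~S\'ark\"ozy, Monochromatic bounded degree subgraph partitions, {\em Discrete Math.} {\bf 339} (2016).
\bibitem{GyS} A.~Gy\'arf\'as and G.~N.~S\'ark\"ozy, Monochromatic path and cycle partitions in hypergraphs, {\em Electron. J. Combin.} {\bf 20} (2013).
\bibitem{HW} D.~Haussler and E.~Welzl, $\varepsilon$-nets and simplex range queries, {\em Discrete Comput. Geom.} {\bf 2} (1987).
\bibitem{I} Y.~Ishigami, Linear Ramsey numbers for bounded-degree hypergraphs, {\tt arXiv:math/0612601}.
\bibitem{M} R.~Montgomery, Spanning trees in random graphs, {\em Adv. Math.} {\bf 356} (2019).
\bibitem{NORS} B.~Nagle, S.~Olsen, V.~R\"odl and M.~Schacht, On the Ramsey number of sparse $3$-graphs, {\em Graphs Combin.} {\bf 24} (2008).
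\bibitem{P} L.~P\'osa, On the circuits of finite graphs, {\em Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl.} {\bf 8} (1963).
\bibitem{Sp} J.~Spencer, Asymptotic lower bounds for Ramsey functions, {\em Discrete Math.} {\bf 20} (1977).
\end{thebibliography}
\end{document}
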